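\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\MM}{\mathbb M}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\mX}{\mathcal X}
\newcommand{\mB}{\mathcal B}
\newcommand{\mC}{\mathcal C}
\newcommand{\mJ}{\mathcal J}
\newcommand{\mK}{\mathcal K}
\newcommand{\mR}{\mathcal R}
\newcommand{\mT}{\mathcal T}
\newcommand{\ba}{\mathbf a}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{Coming down from infinity and synchronisation for singular Burgers equations in the full subcritical regime}
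\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove global well-posedness for the scalar Burgers equation on the torus of dimension $d\geqslant2$, driven by white-in-time Gaussian noise of any subcritical regularity. This includes space-time white noise in $d=3$. Under a Diophantine condition on the direction of the flux, solutions come down from infinity, apart from the Fourier modes on which the equation is linear, and they synchronise exponentially fast in the uniform norm. The proof uses no Cole--Hopf transform, no explicit invariant measure and no expansion in trees. It rests on a single positive solution of the linearised equation, which we control by Gaussian concentration.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

We study the scalar conservation law
\begin{equation}\label{e:main}
\partial_tu+\operatorname{div}(\ba u^2)-\Delta u=\sigma\xi\;,\qquad u(0,\cdot)=u_0\;,
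\end{equation}
on the torus $\TT^d=\RR^d/\ZZ^d$, with $d\geqslant2$. Here $\ba\in\RR^d$ is a fixed vector, $\xi$ is space-time white noise and $\sigma$ is a Fourier multiplier with $|\sigma(k)|\lesssim(1+|k|)^{1+\beta-d/2}$. The solution of the linear equation has regularity just below $-\beta$. Hence \eqref{e:main} is singular for $\beta\geqslant0$, and it is subcritical for $\beta<1$. For every $\beta<1$ we want to construct global solutions, bound them independently of the initial condition, and show that two solutions driven by the same noise satisfy
\begin{equation*}
\|u^1_t-u^2_t\|_\infty\lesssim e^{-ct}\;,\qquad t\gg1\;.
\end{equation*}

For forcing that is regular in space, synchronisation of the viscous Burgers equation goes back to Sinai \cite{Sin91}. Djurdjevac and Rosati \cite{DR22} proved it for conservation laws with Dirichlet boundary, with estimates that do not depend on the initial condition if the flux is coercive. Their barriers require the solution of the linear equation to be differentiable. They left open whether coming down from infinity and global well-posedness can be proven for irregular noise when there is no Cole--Hopf transform. We answer this question for periodic boundary conditions and quadratic flux, all the way to the critical regularity.

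Local solutions of subcritical equations are provided by regularity structures and paracontrolled calculus \cite{Hai14,GIP15,BCCH21}, but global solutions need a mechanism specific to the equation. For the $\Phi^4$ model this is the damping by the cubic term \cite{MW17,CMW23}, which has no analogue in \eqref{e:main}. In dimension one the Burgers equation is the derivative of the KPZ equation, and much is known. Global solutions are constructed in \cite{BG97,GP17,ZZZ22}, and Sauer and Steele \cite{SS26} recently treated the generalised KPZ equation in the full subcritical regime. Synchronisation is proven in \cite{Ros22}, and bounds on the oscillation of the KPZ solution that do not depend on the initial condition in \cite{PV25}. Ji \cite{Ji26} obtains energy estimates for one-dimensional Burgers equations with fractional dissipation, in a range that corresponds to $\beta<2/3$ for the Laplacian.

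In higher dimension, results for singular transport nonlinearities are mainly of two kinds. Some use an explicit Gaussian invariant measure, as in \cite{DD02} for the two-dimensional Navier--Stokes equations, or in the study \cite{CGT24} of the critical and supercritical Burgers equation with conservative noise. No such measure is known for \eqref{e:main} in general. Others use energy estimates. In this way Hairer and Rosati \cite{HR24} obtained global solutions, and Hairer and Zhao \cite{HZ25} ergodicity, for the two-dimensional Navier--Stokes equations at the borderline regularity $\beta=0$. We are not aware of an earlier global theory for \eqref{e:main} with $d\geqslant2$ and $\beta>0$.

Our first ingredient is a solution theory without trees. Let $v$ be the solution started from zero, and let $\rho$ solve the equation linearised around $v$, with initial value one. We write any other solution as $u=v+\rho f$. Then $f$ is regular enough that the only singular product left is $v\rho$. Multiplicative changes of variables appear in \cite{HL15,JP23}, and $\rho$ resembles the Jacobian of the Zvonkin transform in \cite{ZZZ22,Ji26}. In those works the corrector is built from finitely many explicit stochastic objects, and the number of such objects would diverge as $\beta\uparrow1$. We estimate $v\rho$ directly. Its Malliavin derivative is given by the same linearised equation, so it is small as long as $v\rho$ is small, and a continuity argument in the amplitude of the noise closes the estimate. The use of the Gaussian Poincar\'e inequality is borrowed from \cite{LOTT24,HS24}, where it is applied to each term of an expansion. It is combined with symmetry, as here, in \cite{CM26}.

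The second ingredient is a substitute for Oleinik's one-sided bound \cite{Ole57}, which fails for singular noise. A solution of size $M$ is close to a solution of the unforced equation with an error of size $o(M^2)$ in the flux. An averaged form of Oleinik's bound therefore survives on every scale, with errors that can be summed. Comparing large solutions with the deterministic dynamics is also the principle behind \cite{CG25}. Finally, synchronisation follows, as in \cite{DR22}, from a strict $L^1$ contraction on a positive fraction of time intervals. We obtain the contraction from Nash's argument \cite{Nas58,FS86}.

We do not treat Dirichlet boundary conditions, or fluxes of higher degree, which are subcritical only for some $\beta<1/2$. Our estimates are not uniform in the viscosity, which we have set to one.

\subsection*{Notation and conventions}

We write $\partial=\ba\cdot\nabla$, so that the nonlinearity is $\partial(u^2)$, and $P_t=e^{t\Delta}$. The space $\mC^s$ is the Besov space $B^s_{\infty,\infty}(\TT^d)$. Time is often written as a subscript, and $1_I$ is the indicator of a time interval $I$. Constants $c,C$, and those implicit in $\lesssim$, may depend on the parameters in Assumptions~\ref{a:main} and~\ref{a:long} and on $\sup_n\|\sigma_n\|_*$, but never on the index $n$ of the regularisation.

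\section{Main results}

\begin{assumption}\label{a:main}
We impose the following conditions throughout.
\begin{enumerate}
\item \textbf{(Flux)} We have $d\geqslant2$ and $\ba\in\RR^d\setminus\{0\}$.
\item \textbf{(Noise)} The noise $\xi$ is white on $\RR\times\TT^d$. The symbol $\sigma\colon\ZZ^d\to\RR$ is even, and for some $\beta\in[0,1)$
\[
\|\sigma\|_*=\sup_{k}|\sigma(k)|(1+|k|)^{d/2-1-\beta}<\infty\;.
\]
\item \textbf{(State space)} We fix any $\alpha\in(\beta,1)$ and let $\mX$ be the closure of $C^\infty(\TT^d)$ in $\mC^{-\alpha}$.
\end{enumerate}
\end{assumption}

Space-time white noise corresponds to $\beta=d/2-1$, so it is allowed for $d=2,3$. No lower bound on $\sigma$ is required. A flux of degree $m$ is subcritical when $(m-1)\beta<1$. For $\beta\geqslant1/2$, equation \eqref{e:main} is therefore the most general subcritical conservation law with polynomial flux, up to a linear term that can be removed by a moving frame.

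\begin{definition}
A \emph{regularisation} is a sequence of real, even, rapidly decreasing symbols $\sigma_n$ that converge pointwise to $\sigma$ and satisfy $\sup_n\|\sigma_n\|_*<\infty$. For smooth $u_0$, we write $\Phi^n_{s,t}u_0$ for the solution at time $t$ of \eqref{e:main}, with $\sigma_n$ in place of $\sigma$, started from $u_0$ at time $s$.
\end{definition}

These solutions are smooth in space and global, as one sees by subtracting the solution of the linear equation and applying the maximum principle. They converge without any counterterm.

\begin{theorem}\label{t:wp}
Under Assumption~\ref{a:main}, for every $s\in\RR$ there is a random continuous map $(t,u_0)\mapsto\Phi_{s,t}u_0$ from $[s,\infty)\times\mX$ to $\mX$ such that, for every regularisation and all $R,t_*>0$,
\[
\sup_{u_0\in C^\infty,\ \|u_0\|_\mX\leqslant R}\ \sup_{s\leqslant t\leqslant s+t_*}\|\Phi^n_{s,t}u_0-\Phi_{s,t}u_0\|_\mX\longrightarrow0\quad\text{in probability.}
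\]
Almost surely $\Phi_{s,t}$ is Lipschitz on bounded sets, locally uniformly in $t$. For $r\leqslant s\leqslant t$ we have $\Phi_{s,t}\circ\Phi_{r,s}=\Phi_{r,t}$ almost surely. In particular $\Phi$ defines a Feller Markov process on $\mX$.
\end{theorem}

To describe the long-time behaviour, let $\bar u$ be the projection of $u$ onto the Fourier modes with $k\cdot\ba=0$. This is the average of $u$ over the closure of $\RR\ba$ in $\TT^d$, so the projection is a contraction on $L^\infty$ and on $\mX$. It annihilates the nonlinearity. Hence $\bar u$ solves a linear equation and cannot come down from infinity. Let $\mX_0$ be the subspace of $\mX$ of elements with mean zero, and set
\[
\mB_R=\{u_0\in\mX_0\;:\;\|\bar u_0\|_\mX\leqslant R\}\;.
\]

\begin{assumption}\label{a:long}
We have $\sigma(0)=0$, and for some $c>0$ and $\nu\geqslant0$
\begin{equation}\label{e:dio}
|k\cdot\ba|\geqslant c|k|^{-\nu}\qquad\text{for all }k\in\ZZ^d\text{ with }k\cdot\ba\neq0\;.
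\end{equation}
\end{assumption}

Condition \eqref{e:dio} holds for all rational directions, and for almost every $\ba$. For almost every $\ba$ the projection $\bar u$ is just the mean of $u$. In that case $\mB_0=\mX_0$, and the next two results are uniform over all initial conditions of mean zero.

\begin{theorem}\label{t:cdfi}
Under Assumptions~\ref{a:main} and~\ref{a:long}, for all $p\geqslant1$, $R\geqslant0$ and $t>0$,
\[
\EE\Big[\sup_{u_0\in\mB_R}\|\Phi_{0,t}u_0\|_\mX^p\Big]^{1/p}\leqslant C_p\,(1+Re^{-t})\,(1\wedge t)^{-2(d+\nu+2)}\;.
\]
\end{theorem}

\begin{theorem}\label{t:sync}
Under Assumptions~\ref{a:main} and~\ref{a:long}, there is a stationary adapted process $(u^*_t)_{t\in\RR}$ in $\mX_0$ with $\Phi_{s,t}u^*_s=u^*_t$ almost surely for $s\leqslant t$, such that for all $R\geqslant0$ and $t\geqslant1$
\[
\EE\Big[\sup_{u_0\in\mB_R}\|\Phi_{0,t}u_0-u^*_t\|_\infty\Big]\leqslant C(1+R)^2e^{-ct}\;.
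\]
In particular, the law of $u^*_0$ is the only invariant probability measure on $\mX_0$.
\end{theorem}

Thus differences of solutions are bounded functions, although the solutions themselves are distributions. Some arithmetic condition is necessary in Theorem~\ref{t:cdfi}, even for $\sigma=0$. Indeed, let $V(s,y)=-\partial_y\log(2+e^{-4\pi^2s}\cos2\pi y)$. If $k\cdot\ba\neq0$, then
\[
u(t,x)=\frac{|k|^2}{k\cdot\ba}\,V(|k|^2t,k\cdot x)
\]
is a solution with $\bar u=0$. If $0<|k\cdot\ba|\leqslant e^{-|k|^3}$ for infinitely many $k$, these solutions form an unbounded family in $\mX$ at every time.

\section{A priori estimates}

In this section we prove Theorems~\ref{t:wp} and~\ref{t:cdfi}. After increasing $\beta$ slightly, we may assume that $0<\beta<\alpha$ and $\|\sigma_n-\sigma\|_*\to0$. We fix
\[
\kappa=\tfrac14\min\{\alpha-\beta,1-\alpha\}\;,\qquad\gamma=\alpha+\kappa\;,\qquad\theta=\frac1{2(d+\nu+2)}\;,
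\]
with $\nu=0$ when \eqref{e:dio} is not assumed. Most estimates concern a time window $[0,T]$ with $T\leqslant1$.

\subsection{The linearised equation}

We regard $[0,T]\times\TT^d$ as a subset of the compact space $\MM=(\RR/4\ZZ)\times\TT^d$. Points $z=(t,x)$ have size $|z|=|t|^{1/2}+|x|$, and frequencies have size $|(\omega,k)|=(\omega^2+|k|^4)^{1/4}$. Fix a smooth function $\psi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $S_j$ be the multiplier with symbol $\psi(2^{-j}|(\omega,k)|)$ for $j\geqslant0$, let $S_j=0$ for $j<0$, and let $\Delta_j=S_j-S_{j-1}$. The purely spatial analogues are $S^x_j$ and $\Delta^x_j$. For a mixed Lebesgue space $X=L^r_tL^p_x$ on $\MM$ we set
\[
\|f\|_{s,X}=\sup_{j\geqslant0}2^{js}\|\Delta_jf\|_X\;,
\]
and we write $\|f\|_{s,\infty}$ if $X=L^\infty$. We use the following standard facts, whose proofs are the same as in the isotropic case \cite[Chapter 2]{BCD11}.
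\begin{itemize}
\item (Bernstein's inequality.) If the spectrum of $f$ lies in a ball of radius $C2^j$ about zero, and $r\leqslant r'$, $p\leqslant p'$, then $\|f\|_{L^{r'}_tL^{p'}_x}\lesssim2^{j(2/r-2/r'+d/p-d/p')}\|f\|_{L^r_tL^p_x}$.
\item If the functions $f_j$ have spectra in such balls and $s>0$, then $\|\sum_jf_j\|_{s,X}\lesssim\sup_j2^{js}\|f_j\|_X$.
\item For $0<s<1$ we have $\|f(\cdot+z)-f\|_X\lesssim|z|^s\|f\|_{s,X}$, and $\|\cdot\|_{s,\infty}$ is equivalent to the parabolic H\"older norm.
\end{itemize}

Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[3/2,\infty)$. Define
\[
(\mK F)_t=\int_0^2\chi(s)P_sF_{t-s}\ud s\;,\qquad\mJ=-\partial\mK\;.
\]
If $F$ is supported in $[0,1]$, then $\mK F$ agrees on $[0,1]$ with the Duhamel integral $\int_0^tP_{t-s}F_s\ud s$. The operators $\mK$ and $\mJ$ have smooth parabolic symbols of order $-2$ and $-1$. If $\mT$ has such a symbol of order $-e$, then the kernel $K_j$ of $\Delta_j\mT$ satisfies
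\begin{equation}\label{e:kernel}
\int|K_j(z)|\,|z|^s\ud z\lesssim2^{-j(e+s)}\;,\qquad s\in[0,1]\;.
\end{equation}
It is convenient to write $X_a=L^{2/a}_tL^\infty_x$ for $a\in[0,2]$. Then $\|1_I\|_{X_a}=|I|^{a/2}$, the indices add up in H\"older's inequality, and by Bernstein's inequality
\begin{equation}\label{e:schauder}
\|\mJ F\|_{\gamma,X_a}+\|\mK F\|_{\gamma,X_a}\lesssim\|F\|_{X_{a+1-\gamma}}\;,\qquad0\leqslant a\leqslant1+\gamma\;.
\end{equation}

\begin{lemma}\label{l:comm}
For a bounded function $B$ on $\MM$, let $\mR_Bf=\mJ(Bf)-f\,\mJ B$. Uniformly over $X=L^r_tL^p_x$,
\begin{align}
\|\Delta_j(Bf)-S_jf\,\Delta_jB\|_X&\lesssim2^{-j\kappa}\|B\|_{-\alpha,\infty}\|f\|_{\gamma,X}\;,\label{e:prod}\\
\|\mR_Bf\|_{\gamma,X}&\lesssim\|B\|_{-\alpha,\infty}\|f\|_{\gamma,X}\;.\label{e:comm}
\end{align}
\end{lemma}

\begin{proof}
Normalise the two norms on the right to one. Let $\mT$ be the identity, with $e=0$, or $\mJ$, with $e=1$. We claim that
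\begin{equation}\label{e:claim}
\|\Delta_j\mT(Bf)-S_jf\,\Delta_j\mT B\|_X\lesssim2^{-j(\kappa+e)}\;.
\end{equation}
Decompose $Bf=\sum_iS_{i-3}f\,\Delta_iB+\sum_i\Delta_if\,S_{i+2}B$. The terms of the second sum have norm $O(2^{-i\kappa})$ in $X$, and they contribute only if $i\geqslant j-5$. The terms of the first sum contribute only if $|i-j|\leqslant3$. For such $i$, by \eqref{e:kernel}, commuting $\Delta_j\mT$ with the multiplication by $S_{i-3}f$ costs at most
\[
\|\Delta_iB\|_\infty\int|K_j(z)|\,\|S_{i-3}f(\cdot-z)-S_{i-3}f\|_X\ud z\lesssim2^{j(\alpha-\gamma-e)}\;.
\]
Replacing $S_{i-3}f$ by $S_jf$ afterwards costs the same. This proves \eqref{e:claim}, and in particular \eqref{e:prod}. Next,
\[
\mR_Bf=\sum_j\big(\Delta_j\mJ(Bf)-S_jf\,\Delta_j\mJ B\big)-\sum_j\Delta_jf\,S_{j-1}\mJ B\;.
\]
Since $\|\mJ B\|_\infty\lesssim\|\mJ B\|_{1-\alpha,\infty}\lesssim1$, the $j$th term of each sum has norm $O(2^{-j\gamma})$ in $X$. Its spectrum lies in a ball of radius $2^{j+2}$, and \eqref{e:comm} follows.
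\end{proof}

By a \emph{drift} we mean a function $b$ on $\MM$ that vanishes outside $[0,T]$ and belongs to $C([0,T];C^\infty(\TT^d))$. For $G\in X$, the equation
\begin{equation}\label{e:lin}
w=G+\mJ(bw)
\end{equation}
has a unique solution in $X$. Indeed, on $[0,T]$ it is a Volterra equation with a kernel of size $(t-s)^{-1/2}$, and the values on $[0,T]$ determine the others. For $\tau\leqslant T$, the solution on $[0,\tau]$ depends only on the restriction of $G$ to $[0,\tau]$. Let $\rho$ be the solution with $G=1$, and set
\[
B=b\rho\;,\qquad\text{so that}\qquad\rho=1+\mJ B\;.
\]

\begin{definition}
A drift is \emph{tame} if $\|B\|_{-\alpha,\infty}\leqslant\eta_0$. Here $\eta_0\in(0,1)$ is a constant so small that this implies $|\rho-1|\leqslant1/4$, and that $\mR_B$ has operator norm at most $1/2$ for each of the norms $\|\cdot\|_{\gamma,X}$.
\end{definition}

For a tame drift we also have $\|\rho\|_{\kappa,\infty}\lesssim1$. All our estimates depend on $b$ only through $B$, by the next observation.

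\begin{lemma}\label{l:rep}
If $b$ is tame and $\|G\|_{\gamma,X}<\infty$, the solution of \eqref{e:lin} is $w=\rho f$, where
\[
f=(1-\mR_B)^{-1}G\;,\qquad\|f\|_{\gamma,X}\leqslant2\|G\|_{\gamma,X}\;.
\]
\end{lemma}

\begin{proof}
The identity $f=G+\mR_Bf$ can be rewritten as $f(1+\mJ B)=G+\mJ(Bf)$, which is \eqref{e:lin} for $w=\rho f$.
\end{proof}

To compare two tame drifts we will use $\rho-\rho'=\mJ(B-B')$ and
\begin{equation}\label{e:res}
(1-\mR_B)^{-1}-(1-\mR_{B'})^{-1}=(1-\mR_B)^{-1}\mR_{B-B'}(1-\mR_{B'})^{-1}\;.
\end{equation}

\subsection{Coming down from infinity}

If $u$ and $v$ solve the same regularised equation and $b=2v1_{[0,T]}$, then $w=u-v$ is a classical solution of
\begin{equation}\label{e:w}
\partial_tw+\partial(w^2+bw)=\Delta w\qquad\text{on }[0,T]\times\TT^d\;.
\end{equation}
This is a linear continuity equation with drift $(w+b)\ba$, so $\|w_t\|_{L^1}$ does not increase. Moreover, $\bar w$ solves the heat equation. The following estimate is deterministic.

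\begin{proposition}\label{p:cdfi}
Let $b$ be tame and let $w$ solve \eqref{e:w}. For $0\leqslant s<t\leqslant T$ we have
\begin{align}
\|w_t\|_\infty&\lesssim(t-s)^{-1/\theta}+\|w_s\|_{L^1}^2\;,\label{e:cd1}\\
\|w_t\|_\infty&\lesssim(t-s)^{-1/\theta}+\|\bar w_s\|_\infty\qquad\text{if \eqref{e:dio} holds.}\label{e:cd2}
\end{align}
If $M\geqslant4/T$ and $|w|\leqslant M$ on $[T/2,T]$, then $\|w_T\|_{\mC^\kappa}\lesssim M^2$.
\end{proposition}

\begin{proof}
\textit{Step 1: a H\"older estimate.} Suppose that $|w|\leqslant2M$ on $[t-2\ell,t]\subseteq[s,T]$, with $M\geqslant1/\ell$. Let $\zeta$ be a cutoff in time that vanishes before $t-2\ell$, equals $1$ after $t-\ell$, and satisfies $|\zeta'|\lesssim1/\ell$. On $[0,t]$ the function $\zeta w$ solves \eqref{e:lin} with
\[
G=\mJ(1_{[0,t]}\zeta w^2)+\mK(1_{[0,t]}\zeta'w)\;.
\]
By \eqref{e:schauder} and Lemma~\ref{l:rep}, there is a function $f$ on $\MM$ such that
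\begin{equation}\label{e:f}
w=\rho f\ \text{ on }[t-\ell,t]\;,\qquad\|f\|_{\gamma,\infty}\lesssim M^2\ell^{(1-\gamma)/2}\;,\qquad\|f\|_\infty\leqslant3M\;.
\end{equation}
For the last property we truncate $f$ at the levels $\pm3M$. This does not increase its H\"older norm, and does not change it on $[t-\ell,t]$ because $\rho\geqslant3/4$. In particular $\|w_t\|_{\mC^\kappa}\lesssim M^2$. Taking $t=T$ and $\ell=T/4$ gives the last claim of the proposition.

In Steps 2 to 4 we keep the assumption of Step 1, with $M\geqslant2$, and we choose
\[
\ell=M^{-\theta}\;,\qquad\mu=\theta(1-\gamma)/4\;.
\]
Then $\|f\|_{\gamma,\infty}\lesssim M^{2-2\mu}$, and $2\mu\leqslant\min\{\theta,1-\alpha\}$.

\textit{Step 2: the error in the flux.} The function $Q=Bf$ equals $bw$ on $[t-\ell,t]$. By \eqref{e:prod} and \eqref{e:f},
\[
\|\Delta_jQ\|_\infty\lesssim M2^{j\alpha}+M^{2-2\mu}2^{-j\kappa}\;.
\]
Choose $J$ with $M\leqslant2^J<2M$, and define $y=-\partial(\partial_t-\Delta)^{-1}(Q-S_JQ)$ by Fourier series on $\MM$. Summing over $j\leqslant J$ and over $j>J$ respectively, we find
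\[
\|S_JQ\|_\infty\lesssim M^{2-2\mu}\;,\qquad\|y\|_\infty\lesssim\sum_{j>J}2^{-j}\|\Delta_jQ\|_\infty\lesssim M^{1-2\mu}\;.
\]
Hence on $[t-\ell,t]$ the continuous function $\tilde w=w-y$ is a weak solution of
\begin{equation}\label{e:tilde}
\partial_t\tilde w+\partial(\tilde w^2+E)=\Delta\tilde w\;,\qquad E=S_JQ+w^2-\tilde w^2\;,\qquad\|E\|_\infty\lesssim M^{2-2\mu}\;.
\end{equation}

\textit{Step 3: averages along $\ba$.} Let $A_rg(x)=r^{-1}\int_0^rg(x+\lambda\ba)\ud\lambda$ and $r_0=M^{1-\mu-\theta}$. Fix $0<r\leqslant r_0$ and put $\tau=rM^{\mu-1}\leqslant\ell$. Let $U$ solve $\partial_tU+\partial(U^2)=\Delta U$ on $[t-\tau,t]$, with $U_{t-\tau}=\tilde w_{t-\tau}$. The function $q=\partial U$ solves $\partial_tq+2U\partial q+2q^2=\Delta q$, so the maximum principle gives Oleinik's bound $\partial U_t\leqslant1/(2\tau)$.

Next, let $\phi$ solve $(\partial_t-\Delta)\phi=U^2-\tilde w^2-E$ with $\phi_{t-\tau}=0$. Duhamel's formula shows that $\partial\phi=\tilde w-U$. Therefore
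\[
\partial_t\phi+(\tilde w+U)\partial\phi-\Delta\phi=-E\;,
\]
and $\|\phi_t\|_\infty\leqslant\tau\|E\|_\infty$ by the maximum principle for strong solutions. Since $A_r\partial\phi(x)=r^{-1}(\phi(x+r\ba)-\phi(x))$, we obtain for all $x$
\begin{equation}\label{e:oleinik}
A_r\tilde w_t(x+r\ba)-A_r\tilde w_t(x)\leqslant\frac r{2\tau}+\frac{4\tau\|E\|_\infty}r\leqslant CM^{1-\mu}\;.
\end{equation}
Now $A_{2r}\tilde w_t(x)$ is the mean of the two averages on the left. Thus \eqref{e:oleinik} gives both
\[
A_r\tilde w_t(x)\geqslant A_{2r}\tilde w_t(x)-CM^{1-\mu}\qquad\text{and}\qquad A_r\tilde w_t(x+r\ba)\leqslant A_{2r}\tilde w_t(x)+CM^{1-\mu}\;.
\]
It follows that $\|A_r\tilde w_t\|_\infty\leqslant\|A_{2r}\tilde w_t\|_\infty+CM^{1-\mu}$. By Step 1 we have $\|w_t-A_rw_t\|_\infty\lesssim M^2r^\kappa$, which is of order one for $r=2^{-i}r_0$ and some $i\lesssim\log M$. Summing over these dyadic scales, and using the bound on $y$, we conclude that
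\[
\|w_t\|_\infty\leqslant\|A_{r_0}\tilde w_t\|_\infty+CM^{1-\mu}\log M\;.
\]

\textit{Step 4: the longest average.} By \eqref{e:tilde} we have $|(\partial_t-\Delta)A_{r_0}\tilde w|\lesssim M^2/r_0$. We use this on an interval of length $\tau=M^{-\theta-2\mu}$, for which $M^{-2\theta}\leqslant\tau\leqslant\ell$ and $\tau M^2/r_0=M^{1-\mu}$. This gives
\[
\|w_t\|_\infty\leqslant\|P_\tau A_{r_0}w_{t-\tau}\|_\infty+CM^{1-\mu}\log M\;.
\]
The first term on the right is at most $C\tau^{-d/2}\|w_s\|_{L^1}\leqslant CM^{1/2}\|w_s\|_{L^1}$. Under \eqref{e:dio} we have a second bound. The symbol of $A_{r_0}$ equals one if $k\cdot\ba=0$, and otherwise it is $O(|k|^\nu/r_0)$. Hence the same term is at most
\[
\|\bar w_s\|_\infty+\frac{CM}{r_0}\sum_{k\neq0}|k|^\nu e^{-4\pi^2\tau|k|^2}\leqslant\|\bar w_s\|_\infty+CM^{\theta(d+\nu+2)}=\|\bar w_s\|_\infty+CM^{1/2}\;.
\]

\textit{Step 5: iteration.} Let $M_1=C_1(1+\|w_s\|^2_{L^1})$, or $M_1=C_1(1+\|\bar w_s\|_\infty)$ if \eqref{e:dio} holds. For $C_1$ large, Step 4 shows the following. If $M\geqslant M_1$ and $|w|\leqslant2M$ on $[s',T]$ for some $s'\geqslant s$, then $|w|\leqslant M$ on $[s'+2M^{-\theta},T]$. Since $w$ is bounded, we can apply this successively to $2^iM,2^{i-1}M,\dots,M$, for some large $i$. The time lost is at most $2\sum_{i\geqslant0}(2^iM)^{-\theta}=C_2M^{-\theta}$. Choosing $M=\max\{M_1,(C_2/(t-s))^{1/\theta}\}$ proves \eqref{e:cd1} and \eqref{e:cd2}.
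\end{proof}

\subsection{Stochastic estimates}

We now show that the solution started from zero gives a tame drift with high probability. We realise the noise on $[0,T]$ as $\xi=\dot W$, where $W$ lies in the closure $\Omega$ of the smooth paths started at zero in $C^{1/3}([0,T];H^{-d}(\TT^d))$. For $h\in L^2([0,T]\times\TT^d)$, let $D_h$ be the derivative in the direction $\xi\mapsto\xi+h$, and let $|DF|$ be the supremum of $|D_hF|$ over $\|h\|_{L^2}\leqslant1$.

We use two classical inequalities for a bounded, locally Lipschitz function $F$ on $\Omega$, see \cite{Pis86,Bog98}. For $2\leqslant q<\infty$ we have the Poincar\'e inequality $\EE|F-\EE F|^q\leqslant C_q\EE|DF|^q$. If $F$ is $L$-Lipschitz in the directions $h$, then $\operatorname{Var}F\leqslant L^2$ and $\PP(F\geqslant\EE F+r)\leqslant e^{-r^2/(2L^2)}$.

\begin{lemma}\label{l:gauss}
Let $(\mathcal I,\mathfrak m)$ be a $\sigma$-finite measure space, let $2\leqslant q<\infty$, and let $(F_\iota)_{\iota\in\mathcal I}$ be real $C^1$ functions on $\Omega$ that define a $C^1$ map $F\colon\Omega\to L^q(\mathfrak m)$ with $F(0)=0$. Write $N=\|F\|_{L^q(\mathfrak m)}$, and assume the following for some $\eta,L>0$.
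\begin{enumerate}
\item For each $\iota$ there is a linear measure-preserving map of $\Omega$ that leaves $N$ invariant and changes the sign of $F_\iota$.
\item On $\{N\leqslant\eta\}$ each $F_\iota$ is bounded, and $\int|DF_\iota|^q\,\mathfrak m(\mathrm d\iota)\leqslant L^q$.
\end{enumerate}
There is $c_q>0$ such that if $L\leqslant c_q\eta$, then $\PP(N\geqslant\eta)\leqslant\exp(-\eta^2/(4L^2))$.
\end{lemma}

\begin{proof}
By the second assumption, $N\wedge\eta$ is $L$-Lipschitz in the directions $h$. Let $\zeta$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $[0,\eta/2]$ and to $0$ on $[\eta,\infty)$, with $|\zeta'|\leqslant4/\eta$. By the first assumption $F_\iota\zeta(N)$ has mean zero, and
\[
|D(F_\iota\zeta(N))|\leqslant1_{\{N\leqslant\eta\}}\big(|DF_\iota|+4L|F_\iota|/\eta\big)\;.
\]
We apply the Poincar\'e inequality and integrate over $\iota$, to obtain
\begin{equation}\label{e:gap}
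\EE\big[N^q1_{\{N\leqslant\eta/2\}}\big]\leqslant C_q(5L)^q\;.
\end{equation}
For $\lambda\in[0,1]$ the family $W\mapsto F(\lambda W)$ satisfies the same assumptions, so the same conclusions hold for $N_\lambda(W)=N(\lambda W)$.

The function $\lambda\mapsto\EE[N_\lambda\wedge\eta]$ is continuous and vanishes at zero. Suppose that it takes the value $\eta/4$. If $c_q$ is small, Chebyshev's inequality gives $\PP(\eta/8\leqslant N_\lambda\leqslant3\eta/8)\geqslant1/2$, and this contradicts \eqref{e:gap}. Hence $\EE[N\wedge\eta]<\eta/4$, and the claim follows by concentration.
\end{proof}

Fix two indices $n,n'$. Let $v_t=\Phi^n_{0,t}0$ and $b=2v1_{[0,T]}$, with the corresponding $\rho$ and $B$. Primed quantities refer to $n'$.

\begin{proposition}\label{p:good}
There are $T_0\in(0,1]$ and $c>0$ with the following property. Let $T\leqslant T_0$ and let $\delta>0$ satisfy $\delta\geqslant\|\sigma_n-\sigma_{n'}\|_*$. With probability at least $1-\exp(-cT^{-\kappa})$, both $b$ and $b'$ are tame and
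\begin{equation}\label{e:good}
\sup_{t\leqslant T}\big(\|v_t\|_\mX+\|v'_t\|_\mX\big)\leqslant1\;,\qquad\|B-B'\|_{-\alpha,\infty}+\sup_{t\leqslant T}\|v_t-v'_t\|_\mX\leqslant\delta\;.
\end{equation}
\end{proposition}

\begin{proof}
\textit{Step 1: the functionals.} Fix $q>(d+2)/\kappa$. Let $F$ be the family consisting of
\[
2^{-j(\alpha-\kappa)}\Delta_jB(z)\qquad\text{and}\qquad2^{-j(\alpha-\kappa)}|t-s|^{-\kappa/2}\Delta^x_j(v_t-v_s)(x)\;,
\]
for $j\geqslant0$, $z\in\MM$, $x\in\TT^d$ and $s\neq t$ in $[0,T]$. We use the counting measure in $j$ and the Lebesgue measure in the other indices. By Bernstein's inequality, the Garsia--Rodemich--Rumsey inequality \cite{GRR70} and $v_0=0$,
\begin{equation}\label{e:embed}
\|B\|_{-\alpha,\infty}+\sup_{t\leqslant T}\|v_t\|_\mX\lesssim\|F\|_{L^q}\;,
\end{equation}
uniformly in $T\leqslant1$. The same holds for differences.

We will apply Lemma~\ref{l:gauss} to the union of the three families $F$, $F'$ and $(F-F')/\delta$. By \eqref{e:embed} we can fix $\eta\in(0,1)$ such that $N\leqslant\eta$ implies all the claimed bounds. Each functional is then bounded on $\{N\leqslant\eta\}$. Since $\sigma_n$ decreases rapidly, the maps $W\mapsto v\in C^{1/3}([0,T];C(\TT^d))$ and $W\mapsto B\in L^\infty(\MM)$ are $C^1$, and they vanish at $W=0$. This gives the regularity required in the lemma.

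For $x_0\in\TT^d$, the reflection $W(t,x)\mapsto-W(t,2x_0-x)$ preserves the law of the noise and commutes with $\sigma_n$. By uniqueness, it transforms $v$, $\rho$ and $B$ into
\[
-v(t,2x_0-x)\;,\qquad\rho(t,2x_0-x)\;,\qquad-B(t,2x_0-x)\;.
\]
So it preserves $N$ and changes the sign of every functional whose spatial index is $x_0$. It remains to bound the derivatives on $\{N\leqslant\eta\}$. Fix $h$ with $\|h\|_{L^2}\leqslant1$, extended by zero to $\MM$.

\textit{Step 2: the derivative of $v$.} On $[0,T]$ the function $D_hv$ solves \eqref{e:lin} with $G=\mK(\sigma_nh)$. Define $p$ and $m$ by
\[
\frac{d+2}p=\beta+\gamma+\kappa\;,\qquad\frac dm=\beta+2\kappa\;.
\]
Since $d\geqslant2$, one checks that $2\leqslant p\leqslant m$ and $d/p<1+\beta$. Bernstein's inequality in space gives
\[
\|S^x_{j+1}\sigma_nh_t\|_{L^p}\lesssim\|\sigma_n\|_*2^{j(1+\beta-d/p)}\|h_t\|_{L^2}\;.
\]
With $r=2/(1+\kappa)$ we have $\|h\|_{L^r_tL^2_x}\leqslant T^{\kappa/2}$. Using Bernstein's inequality in time as well, we obtain
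\[
\|\Delta_jG\|_{L^p(\MM)}\lesssim2^{-2j}\,2^{j(1+\kappa-2/p)}\,2^{j(1+\beta-d/p)}\,T^{\kappa/2}\|\sigma_n\|_*=2^{-j\gamma}T^{\kappa/2}\|\sigma_n\|_*\;.
\]
By Lemma~\ref{l:rep}, $D_hv=\rho f$ on $[0,T]$, with $\|f\|_{\gamma,L^p}\lesssim T^{\kappa/2}$. Set $Y=L^\infty_tL^m_x$. Since $(d+2)/p-d/m=\gamma-\kappa$, Bernstein's inequality yields $\|f\|_{\kappa,Y}\lesssim T^{\kappa/2}$. Together with $\|\rho\|_{\kappa,\infty}\lesssim1$, this shows that
\[
\|D_hv_t-D_hv_s\|_{L^m}\lesssim T^{\kappa/2}|t-s|^{\kappa/2}\;.
\]
As $d/m\leqslant\alpha-2\kappa$, the functionals built from $v$ satisfy $|DF_\iota|\lesssim T^{\kappa/2}2^{-j\kappa}$.

\textit{Step 3: the derivative of $B$.} Let $H=\rho D_hb=2\rho^2f1_{[0,T]}$, so that $\|H\|_Y\lesssim T^{\kappa/2}$. The function $D_h\rho$ solves \eqref{e:lin} with $G=\mJ H$. By Lemma~\ref{l:rep}, $D_h\rho=\rho g$ with $\|g\|_{\gamma,Y}\lesssim T^{\kappa/2}$. Hence $D_hB=H+Bg$, and
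\begin{equation}\label{e:DB}
\Delta_jD_hB=\Delta_jH+\big(\Delta_j(Bg)-S_jg\,\Delta_jB\big)+S_jg\,\Delta_jB\;.
\end{equation}
By \eqref{e:prod} and Bernstein's inequality, the first two terms are uniformly bounded by $CT^{\kappa/2}2^{jd/m}\leqslant CT^{\kappa/2}2^{j(\alpha-2\kappa)}$. Moreover $\|S_jg\|_\infty\lesssim T^{\kappa/2}$, because $\gamma>d/m$. Evaluating \eqref{e:DB} at $z$ and taking the supremum over $h$, we find for all the functionals in $F$ that
\begin{equation}\label{e:DF}
|DF_\iota|\lesssim T^{\kappa/2}\big(2^{-j\kappa}+|F_\iota|\big)\;.
\end{equation}
The same holds for $F'$.

\textit{Step 4: differences.} The functions $\rho$, $f$, $H$, $g$ and the middle term of \eqref{e:DB} are obtained from $(B,\sigma_n)$ by the bounded multilinear operations above and by inverting $1-\mR_B$. On $\{N\leqslant\eta\}$ we have $\|B-B'\|_{-\alpha,\infty}\leqslant\delta$ and $\|\sigma_n-\sigma_{n'}\|_*\leqslant\delta$. By \eqref{e:res}, the differences of all these functions therefore obey the same bounds with an additional factor $\delta$. For the last term of \eqref{e:DB} we write
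\[
S_jg\,\Delta_jB-S_jg'\,\Delta_jB'=S_j(g-g')\,\Delta_jB+S_jg'\,\Delta_j(B-B')\;.
\]
Altogether,
\[
|D(F_\iota-F'_\iota)|/\delta\lesssim T^{\kappa/2}\big(2^{-j\kappa}+|F_\iota|+|F_\iota-F'_\iota|/\delta\big)\;.
\]
Together with \eqref{e:DF}, this verifies the second assumption of Lemma~\ref{l:gauss} with $L=CT^{\kappa/2}$, and the lemma gives the result for $T_0$ small.
\end{proof}

\subsection{Well-posedness and moment bounds}

\begin{lemma}\label{l:stab}
Suppose that $b,b'$ are tame and that \eqref{e:good} holds. Let $u_t=\Phi^n_{0,t}u_0$ and $u'_t=\Phi^{n'}_{0,t}u'_0$, where $u_0,u'_0$ are smooth and have norm at most $R$ in $\mX$. Then
\[
\sup_{t\leqslant T}\|u_t\|_\mX\leqslant C(R,T)\;,\qquad\sup_{t\leqslant T}\|u_t-u'_t\|_\mX\leqslant C(R,T)\big(\delta+\|u_0-u'_0\|_\mX\big)\;.
\]
\end{lemma}

\begin{proof}
Let $w=u-v$ and $w'=u'-v'$. The function $G_0=\mK(\delta_{\{t=0\}}\otimes u_0)$ equals $P_tu_0$ on $[0,1]$. For $\tau\leqslant T$, Lemma~\ref{l:rep} gives $w=\rho f^\tau$ on $[0,\tau]$, where
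\[
f^\tau=(1-\mR_B)^{-1}\big(G_0+\mJ(1_{[0,\tau]}w^2)\big)\;.
\]
Write $\tn f=\|f\|_{\gamma,X_{\alpha+\gamma}}$. Bernstein's inequality gives $\|f\|_{X_\gamma}\lesssim\tn f$ and
\[
\|\Delta_jG_0\|_{X_{\alpha+\gamma}}\lesssim2^{-2j}2^{j(2-\alpha-\gamma)}\|S^x_{j+1}u_0\|_\infty\lesssim2^{-j\gamma}\|u_0\|_\mX\;.
\]
Since $1+\alpha-2\gamma\geqslant2\kappa$, we deduce from \eqref{e:schauder} that for every interval $I\subseteq[0,T]$
\begin{equation}\label{e:bil}
\tn{\mJ(1_Igg')}\lesssim\|1_Igg'\|_{X_{1+\alpha}}\leqslant|I|^\kappa\|1_Ig\|_{X_\gamma}\|1_Ig'\|_{X_\gamma}\;.
\end{equation}
Thus the continuous function $\phi(\tau)=\|1_{[0,\tau]}w\|_{X_\gamma}$ satisfies $\phi(0)=0$ and $\phi(\tau)\leqslant C(R+\tau^\kappa\phi(\tau)^2)$. It follows that $\phi(\tau_1)\leqslant2CR$ for some $\tau_1=\tau_1(R,T)\in(0,T]$.

For the rest of the proof, constants depend on $R$ and $T$. There is a time $s\leqslant\tau_1/2$ with $\|w_s\|_\infty\lesssim1$, so \eqref{e:cd1} bounds $w$ on $[\tau_1,T]$. Therefore $\phi(T)\lesssim1$ and $\tn{f^\tau}\lesssim1$. The same holds for $w'$.

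Put $\varepsilon=\delta+\|u_0-u'_0\|_\mX$ and $\phi_1(\tau)=\|1_{[0,\tau]}(w-w')\|_{X_\gamma}$. By \eqref{e:res} and \eqref{e:bil}, for $\tau'<\tau$,
\[
\phi_1(\tau)\lesssim\delta+\tn{f^\tau-f'^\tau}\lesssim\varepsilon+\phi_1(\tau')+(\tau-\tau')^\kappa\phi_1(\tau)\;.
\]
Finitely many steps of a fixed small length give $\phi_1(T)+\tn{f^T-f'^T}\lesssim\varepsilon$.

To pass to fixed times, write $w_t=P_tu_0+(\mJ Q)_t$ with $Q=Bf^T+1_{[0,T]}w^2$. By \eqref{e:prod} and Bernstein's inequality,
\[
\|Bf\|_{-2\gamma,\infty}\lesssim\|B\|_{-\alpha,\infty}\tn f\;,\qquad\|gg'\|_{-2\gamma,\infty}\lesssim\|g\|_{X_\gamma}\|g'\|_{X_\gamma}\;.
\]
Hence $\|Q\|_{-2\gamma,\infty}\lesssim1$ and $\|Q-Q'\|_{-2\gamma,\infty}\lesssim\varepsilon$. Finally,
\[
\sup_t\|(\Delta_j\mJ Q)_t\|_{\mC^{-\alpha}}\lesssim2^{j(1-\alpha)}\|\Delta_j\mK Q\|_\infty\lesssim2^{-j(1+\alpha-2\gamma)}\|Q\|_{-2\gamma,\infty}\;.
\]
This is summable in $j$, and the same estimate applies to $Q-Q'$. With \eqref{e:good} the lemma follows.
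\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:wp}]
Take $s=0$, and split $[0,t_*]$ into $k$ windows of length $t_*/k\leqslant T_0$. In each window we restart $v$ and $v'$ from zero. Outside an event of probability $\varepsilon_k=k\exp(-c(k/t_*)^\kappa)$, the conclusion of Proposition~\ref{p:good} holds in all the windows. Applying Lemma~\ref{l:stab} $k$ times, we then obtain
\begin{equation}\label{e:cauchy}
\sup_{t\leqslant t_*}\|\Phi^n_{0,t}u_0-\Phi^{n'}_{0,t}u'_0\|_\mX\leqslant C(R,k,t_*)\big(\delta+\|u_0-u'_0\|_\mX\big)
\end{equation}
for all $R$ and all smooth $u_0,u'_0$ of norm at most $R$. Now $\varepsilon_k\to0$ as $k\to\infty$, and $\delta$ can be taken arbitrarily small for $n,n'$ large. So the sequence $\Phi^n$ is Cauchy in probability in the stated sense. Interleaving two regularisations shows that the limit does not depend on the regularisation.

For $n=n'$ the second bound in \eqref{e:good} is trivial, so \eqref{e:cauchy} holds with $\delta=0$. Pass to an almost surely convergent subsequence. With probability at least $1-\varepsilon_k$ this bound holds for infinitely many $n$, and hence for the limit. Thus the limit is almost surely Lipschitz on bounded sets, and it extends to $\mX$. The flow property passes to the limit, because the convergence is uniform on bounded sets. Since $\Phi_{s,t}$ depends only on the noise in $[s,t]$, the Markov and Feller properties follow.
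\end{proof}

From now on Assumption~\ref{a:long} is in force. We fix a regularisation with $\sigma_n(0)=0$ and prove estimates that are uniform in $n$. Call a window $[t-T,t]$ \emph{good} if the solution $v$ started from zero at time $t-T$ gives a tame drift and has norm at most one in $\mX$ on the window. This event depends only on the noise in the window. For $T\leqslant T_0$ its complement has probability at most $\exp(-cT^{-\kappa})$.

Let $Z_t=\int_0^tP_{t-s}\sigma_n\ud W_s$. Since $\beta<1$, we have $\EE\|Z_t\|^2_{H^{-1}}\lesssim\sum_{k\neq0}|k|^{2\beta-2-d}<\infty$. Hence $\|Z_t\|_{H^{-1}}$ has Gaussian tails, uniformly in $t$ and $n$.

\begin{lemma}\label{l:window}
Let $[t-T,t]\subseteq[0,\infty)$ be good, let $u_0\in\mB_R$ be smooth and let $u_s=\Phi^n_{0,s}u_0$. Then
\[
\sup_{s\in[t-T/2,t]}\|u_s-v_s\|_\infty\leqslant M(t,T):=CT^{-1/\theta}\big(1+\|Z_{t-T}\|_{H^{-1}}+Re^{-t}\big)\;,
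\]
and $\|u_t-v_t\|_{\mC^\kappa}\lesssim M(t,T)^2$.
\end{lemma}

\begin{proof}
For $w=u-v$ we have $\bar w_{t-T}=\bar u_{t-T}=P_{t-T}\bar u_0+\bar Z_{t-T}$. Therefore
\[
\|\bar w_{t-3T/4}\|_\infty\leqslant\|P_{t/4}\bar u_0\|_\infty+\|P_{T/4}Z_{t-T}\|_\infty\lesssim T^{-\alpha/2}Re^{-t}+T^{-(d+2)/4}\|Z_{t-T}\|_{H^{-1}}\;,
\]
where we used that $\bar u_0$ has mean zero. Both claims follow from Proposition~\ref{p:cdfi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cdfi}]
Let $T_j=2^{-j}(t\wedge T_0)$, and let $i$ be the first index such that $[t-T_i,t]$ is good. For $j\geqslant1$ we have $\PP(i=j)\leqslant\exp(-c2^{(j-1)\kappa})$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:mom}
\EE M(t,T_i)^p\leqslant\sum_{j\geqslant0}\PP(i=j)^{1/2}\,\EE\big[M(t,T_j)^{2p}\big]^{1/2}\lesssim_p(1+Re^{-t})^p(1\wedge t)^{-p/\theta}\;.
\end{equation}
By Lemma~\ref{l:window}, $\|\Phi^n_{0,t}u_0\|_\mX\lesssim M(t,T_i)$ for all smooth $u_0\in\mB_R$. Such $u_0$ are dense in $\mB_R$, as one sees by applying the heat semigroup. The result follows from Theorem~\ref{t:wp} and Fatou's lemma.
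\end{proof}

\section{Synchronisation}

Let $u,u'$ be two solutions of the same regularised equation, with smooth initial conditions of mean zero. Their difference $y=u-u'$ has mean zero and solves
\begin{equation}\label{e:diff}
\partial_ty+\partial\big((u+u')y\big)=\Delta y\;.
\end{equation}
In particular $\|y_t\|_{L^1}$ does not increase. We show that it contracts strictly on good windows, although the drift in \eqref{e:diff} is not bounded uniformly in $n$.

\begin{lemma}\label{l:contr}
Let $[0,T]$ be good, and suppose that $|u-v|$ and $|u'-v|$ are at most $M$ on $[T/2,T]$. Then $\|y_T\|_{L^1}\leqslant(1-c_0)\|y_0\|_{L^1}$, for some $c_0=c_0(M,T)>0$.
\end{lemma}

\begin{proof}
Write $u+u'=b+b_1$, so that $|b_1|\leqslant2M$ on $I=[T-\tau,T]$ for $\tau\leqslant T/2$. Let $\varrho$ solve \eqref{e:diff} on $I$, with $\varrho_{T-\tau}=\rho_{T-\tau}$. On $I$, the function $\varrho-\rho$ solves \eqref{e:lin} with $G=\mJ(1_Ib_1\varrho)$. By \eqref{e:schauder} and Lemma~\ref{l:rep},
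\[
\sup_I|\varrho-\rho|\lesssim M\tau^{(1-\gamma)/2}\sup_I|\varrho|\;.
\]
We can thus fix $\tau=\tau(M,T)$ such that $1/2\leqslant\varrho\leqslant2$ on $I$. Note that $\varrho\ud x$ is a probability measure. Below, constants depend on $\tau$.

Let $\pi$ solve \eqref{e:diff} on $I$, starting from a probability density. It is strictly positive after the initial time. With $g=\pi/\varrho$, an integration by parts gives the relative entropy identity (cf.\ \cite{MMP05})
\[
\frac{\mathrm d}{\mathrm dt}\int\Psi(g)\varrho\ud x=-\int\Psi''(g)|\nabla g|^2\varrho\ud x
\]
for smooth $\Psi$. The drift does not appear in it, so we can follow Nash's argument.

First take $\Psi(g)=g^2$ and $\mathcal E=\int g^2\varrho\ud x$. Since $\|g\|_{L^1}\leqslant2$, Nash's inequality $\|g\|_{L^2}^{2+4/d}\lesssim\|g\|_{H^1}^2\|g\|_{L^1}^{4/d}$ gives $\mathcal E'\leqslant-c\mathcal E^{1+2/d}+C\mathcal E$. Hence $\mathcal E\leqslant C$ on the second half of $I$. As $\int g\varrho\ud x=1$, the Paley--Zygmund inequality shows that there the set $\{g\geqslant1/2\}$ has $\varrho$-measure at least $c$.

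Next take $\Psi=\log$. The function $\Lambda=\int\varrho\log g\ud x$ is non-decreasing. On the second half of $I$, as long as $\Lambda\leqslant-\log2$, Poincar\'e's inequality gives
\[
\Lambda'\geqslant c\int(\log g-\Lambda)^2\varrho\ud x\geqslant c\,(\Lambda+\log2)^2\;.
\]
Therefore $\Lambda(T)\geqslant-C$. Since $\int\varrho\,(\log g)_+\ud x\leqslant1$, it follows that $g_T\geqslant e^{-4(C+1)}$ outside a set of $\varrho$-measure at most $1/4$.

Consequently any two such solutions satisfy $\int\min\{\pi_T,\pi'_T\}\ud x\geqslant c_0:=\frac12e^{-4(C+1)}$. We apply this to the normalised positive and negative parts of $y_{T-\tau}$, which have the same mass. This gives $\|y_T\|_{L^1}\leqslant(1-c_0)\|y_{T-\tau}\|_{L^1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sync}]
Let $\mathcal D_t$ be the supremum of $\|\Phi^n_{0,t}u_0-\Phi^n_{0,t}u'_0\|_{L^1}$ over smooth $u_0,u'_0\in\mB_R$. Let $\mathcal H_t$ be the same supremum for the $\mC^\kappa$ norm. By Lemma~\ref{l:window} and \eqref{e:mom},
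\begin{equation}\label{e:start}
\EE\mathcal D_1^2\lesssim(1+R)^2\;,\qquad\sup_{t\geqslant1}\EE\mathcal H_t\lesssim(1+R)^2\;.
\end{equation}

Fix $T\leqslant T_0$ such that a window of length $T$ is good with probability at least $15/16$. Let $t\geqslant2$ and $K=\lfloor t/T\rfloor$, and consider the windows $[kT,(k+1)T]$ with $0\leqslant k<K$. These are good independently of each other. So, outside an event of probability $e^{-cK}$, at most $K/8$ of them fail to be good.

Next, the numbers $z_k=\|Z_{kT}\|_{H^{-1}}$ satisfy $z_0=0$ and $z_{k+1}\leqslant e^{-T}z_k+\zeta_k$, where the $\zeta_k$ are independent and distributed as $z_1$. Hence $\sum_{k<K}z_k\lesssim\sum_{k<K}\zeta_k$. By Chernoff's bound this sum is at most $C_1K$, outside an event of probability $e^{-K}$. In that case $z_k>8C_1$ for at most $K/8$ indices.

Suppose that $t\geqslant2\log(1+R)$. Outside the two exceptional events, at least $K/4-1$ windows are good and satisfy both $z_k\leqslant8C_1$ and $kT\geqslant t/2$. On these windows the bound $M$ of Lemma~\ref{l:window} is at most a fixed constant, so Lemma~\ref{l:contr} applies with a fixed $c_0$. Since $\mathcal D$ does not increase, we obtain $\mathcal D_t\leqslant(1-c_0)^{K/4-1}\mathcal D_1$. On the exceptional events we use $\mathcal D_t\leqslant\mathcal D_1$ and the Cauchy--Schwarz inequality. With \eqref{e:start} this gives
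\[
\EE\mathcal D_t\lesssim(1+R)^2e^{-ct}\;.
\]
For $1\leqslant t\leqslant\max\{2,2\log(1+R)\}$ the same bound, with $c\leqslant1/2$, follows directly from $\EE\mathcal D_1\lesssim1+R$.

We now interpolate, using $\|y\|_\infty\lesssim\|y\|_{L^1}^{\lambda}\|y\|_{\mC^\kappa}^{1-\lambda}$ with $\lambda=\kappa/(d+\kappa)$, H\"older's inequality and \eqref{e:start}. The uniform norm is lower semicontinuous on $\mX$, so Theorem~\ref{t:wp} and Fatou's lemma yield
\begin{equation}\label{e:two}
\EE\Big[\sup_{u_0,u'_0\in\mB_R}\|\Phi_{0,t}u_0-\Phi_{0,t}u'_0\|_\infty\Big]\leqslant C(1+R)^2e^{-ct}\;,\qquad t\geqslant1\;.
\end{equation}

It remains to construct $u^*$. Let $s'\leqslant s-1$ and $s\leqslant t-1$. The random variable $\Phi_{s',s}0$ is independent of the noise after time $s$. By Theorem~\ref{t:cdfi}, its moments in $\mX$ are bounded uniformly in $s$ and $s'$. The flow property and \eqref{e:two} therefore give
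\[
\EE\|\Phi_{s',t}0-\Phi_{s,t}0\|_\infty\lesssim e^{-c(t-s)}\;.
\]
Hence $u^*_t=\lim_{s\to-\infty}\Phi_{s,t}0$ exists in $L^1(\PP;\mX_0)$. It is stationary and adapted, it has all moments, and $\Phi_{s,t}u^*_s=u^*_t$ by the continuity of $\Phi_{s,t}$. Applying \eqref{e:two} conditionally on $u^*_0$, with $R+\|u^*_0\|_\mX$ in place of $R$, proves the stated estimate. In particular the law of $\Phi_{0,t}u_0$ converges to that of $u^*_0$ for every $u_0\in\mX_0$, so the invariant measure is unique.
\end{proof}

\end{document}
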